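\documentclass[12pt, twoside, leqno]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newtheorem*{maintheorem}{Theorem \ref{main}}
\newtheorem*{secondtheorem}{Theorem \ref{large}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dens}{\operatorname{dens}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\baselineskip=17pt

\title{On Lipschitz embeddability of\\ weakly compactly generated spaces\\ into $c_0(\kappa)$ and $\ell_\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2011, Nigel Kalton proved that a Banach space with an unconditional basis and density character at most the continuum bi-Lipschitz embeds into $\ell_\infty$. The case of reflexive spaces was left open. We show that every weakly compactly generated (WCG) space of density at most the continuum embeds into $\ell_\infty$ with distortion $3$, which is optimal. We also show that every WCG space of density $\kappa<\aleph_\omega$ bi-Lipschitz embeds into $c_0(\kappa)$, and we characterize by a linear condition the WCG spaces of any density which do so. Finally, some reflexive space of density $\kappa$ embeds into $c_0(\kappa)$ if and only if $\kappa$ fails the free subset property. Consequently, the statement that a reflexive space embeds into some $c_0(\kappa)$ exactly when its density is less than $\aleph_\omega$ is equiconsistent with the existence of a measurable cardinal.
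\end{abstract}

\section{Introduction}
By a 1974 theorem of Aharoni \cite{aharoni}, $c_0$ contains a bi-Lipschitz copy of every separable metric space. In 1994, Pelant \cite{pelant} described the metric spaces which uniformly embed into some $c_0(\kappa)$ in terms of point-finite covers. In 2016, Swift \cite{swift} did the same for bi-Lipschitz and coarse Lipschitz embeddings, and deduced that a Banach space which coarsely embeds into $c_0(\kappa)$ already bi-Lipschitz embeds. There remains the problem of deciding which Banach spaces have the required covers. Pelant and R\"odl \cite{pr} showed in 1992 that $\ell_p(\omega_\omega)$, $1\leq p<\infty$, does not, and Pelant, Holick\'y and Kalenda \cite{phk} showed in 2006 that $C[0,\omega_1]$ does not. Improving on H\'ajek and Schlumprecht \cite{hs}, H\'ajek, Johanis and Schlumprecht \cite{hjs} excluded all spaces of nontrivial cotype and density at least $\aleph_\omega$.

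In the positive direction, Avart, Komj\'ath and R\"odl \cite{akr} proved in 2013 that $\ell_1(\omega_n)$ has the required covers for every $n\in\N$. This was transferred in \cite{hjs} to spaces of density less than $\aleph_\omega$ whose unit ball uniformly embeds into some $\ell_1(\Gamma)$. These include the spaces $L_p(\mu)$, $1\leq p<\infty$, and the lattices of nontrivial cotype with an unconditional basis or a weak unit. To our knowledge, the problem has been open even for uniformly convex spaces of density $\aleph_1$.

The situation for the target $\ell_\infty$ is similar. Kalton \cite{kalton} showed in 2011 that a space with an unconditional basis and density at most the continuum $\mathfrak c$ bi-Lipschitz embeds into $\ell_\infty$, while $C[0,\omega_1]$ does not even uniformly embed. Whether every reflexive space of density at most $\mathfrak c$ bi-Lipschitz embeds into $\ell_\infty$ is a problem recorded by Godefroy, Lancien and Zizler \cite[Section 5]{glz}.

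We solve both problems for all weakly compactly generated (WCG) spaces. This class contains the reflexive spaces and the spaces $C(K)$ with $K$ Eberlein compact. Our main result reads as follows.

\begin{maintheorem}
Let $X$ be a closed subspace of a Banach space which is WCG or has a $1$-unconditional basis.
\begin{enumerate}[(i)]
\item If $\dens(X)\leq\mathfrak c$, then $X$ $3$-Lipschitz embeds into $\ell_\infty$.
\item If $n\geq 1$ and $\dens(X)\leq\aleph_n$, then $X$ $16n$-Lipschitz embeds into $c_0^+(\omega_n)$.
\item Whatever its density, $X$ coarsely (equivalently, uniformly or bi-Lipschitz) embeds into some $c_0(\kappa)$ if and only if $X$ is the union of a family $\mathcal F$ of separable closed linear subspaces such that, for some $C<\infty$,
\[d\Big(x,\bigcap\mathcal G\Big)\leq C\sup_{Y\in\mathcal G}d(x,Y)\]
for every $x\in X$ and every nonempty $\mathcal G\subseteq\mathcal F$.
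\end{enumerate}
\end{maintheorem}

The constant $3$ and the linear growth in $n$ are optimal, and (i) fails for the larger class of weakly Lindel\"of determined spaces. Together with \cite{hjs}, part (ii) shows that a superreflexive space embeds into some $c_0(\kappa)$ if and only if its density is less than $\aleph_\omega$.

One is led to ask whether the same is true of all reflexive spaces. Relatedly, H\'ajek and Schlumprecht \cite[Problem 4]{hs} asked whether a nonseparable space which coarsely embeds into some $c_0(\kappa)$ must contain $c_0$. By \cite{akr} the answer is negative below $\aleph_\omega$, so what remains is the case of density at least $\aleph_\omega$. We determine the possible densities of embeddable reflexive spaces exactly. A cardinal $\kappa$ has the \emph{free subset property} if every algebra on $\kappa$ with countably many operations has an infinite free subset.

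\begin{secondtheorem}
For an infinite cardinal $\kappa$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\kappa$ does not have the free subset property.
\item Some reflexive space of density $\kappa$ with a $1$-unconditional basis $16$-Lipschitz embeds into $c_0^+(\kappa)$.
\item Some reflexive space of density at least $\kappa$ coarsely embeds into some $c_0(\Gamma)$.
\end{enumerate}
\end{secondtheorem}

Both theorems are proved in ZFC. It follows from them and from known consistency results that the two questions above consistently have negative answers, and that a positive answer to either is equiconsistent with a measurable cardinal (Corollary \ref{independence}).

\section{Preliminaries and notation}
All Banach spaces are real, and $\N=\{1,2,\dots\}$. In a metric space $(X,d)$, $B_r(x)$ denotes an open ball, $\dens(X)$ is the density character, and $d(x,\emptyset)=\infty$. As in \cite{swift}, a \emph{$K$-Lipschitz embedding} is an injection $f$ with $\mathrm{Lip}(f)\mathrm{Lip}(f^{-1})\leq K$, and $c_0^+(\kappa)$ is the positive cone of $c_0(\kappa)$.

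A cover $\mathcal U$ of $X$ is \emph{point-finite} if no point lies in infinitely many of its members. We write $\diam(\mathcal U)$ for the supremum of the diameters of the members. The \emph{Lebesgue number} $\mathcal L(\mathcal U)$ is the supremum of those $R$ for which each set of diameter less than $R$ lies in a member. Swift's modulus is
\[\Delta_X^{(c)}(R)=\inf\{\diam(\mathcal U)\ |\ \mathcal U\mbox{ is a point-finite cover of }X,\ \mathcal L(\mathcal U)\geq R\},\]
and $X$ has the \emph{coarse Stone property} if this modulus is everywhere finite. Coarse and uniform embeddings will enter only through part (iii) of the next theorem.

\begin{theorem}[{\cite[Section 3]{swift}}]
\label{swift}
Let $X$ be a metric space and let $\kappa\geq\dens(X)$ be infinite.
\begin{enumerate}[(i)]
\item If $C\geq1$ and $\Delta_X^{(c)}(R)\leq CR$ for all $R$, then $X$ $K$-Lipschitz embeds into $c_0^+(\kappa)$ for every $K>2C$.
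\item If $X$ $K$-Lipschitz embeds into some $c_0(\Gamma)$, then $\Delta_X^{(c)}(R)\leq 2KR$ for all $R$.
\item If $X$ is a normed space which coarsely or uniformly embeds into some $c_0(\Gamma)$, then it bi-Lipschitz embeds into $c_0(\kappa)$.
\end{enumerate}
\end{theorem}

We call a family $(e_\gamma)_{\gamma\in\Gamma}$ in a Banach space $X$ a \emph{null system} if its span is dense and the subspace
\[N=\{x^*\in X^*\ |\ (x^*(e_\gamma))_{\gamma\in\Gamma}\in c_0(\Gamma)\}\]
is $1$-norming, that is, $N\cap B_{X^*}$ is weak$^*$ dense in the closed unit ball $B_{X^*}$. For $A\subseteq\Gamma$, let $X_A$ be the closed span of $(e_\gamma)_{\gamma\in A}$. This subfamily is a null system for $X_A$.

A $1$-unconditional basis of any cardinality is a null system, since $N$ contains the coordinate functionals. A Banach space $X$ is \emph{WCG} if it is the closed span of a weakly compact set. In that case the Amir--Lindenstrauss theorem \cite{al} provides a weak$^*$-to-weak continuous injective operator $X^*\to c_0(\Gamma)$. Its coordinates are elements of $X$, and they form a null system with $N=X^*$.

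An \emph{algebra} on a set $\Gamma$ is a countable family of operations $\Gamma^k\to\Gamma$, with varying $k\geq1$. A \emph{subalgebra} is a subset, possibly empty, closed under these operations. The subalgebra generated by $S$ is denoted $\langle S\rangle$, and it is countable if $S$ is. A set $F$ is \emph{free} if $\gamma\notin\langle F\setminus\{\gamma\}\rangle$ for all $\gamma\in F$. Suppose $h$ assigns a countable subset of $\Gamma$ to each nonempty finite $s\subseteq\Gamma$. By enumerating the sets $s\cup h(s)$ one obtains an algebra whose subalgebras contain $h(s)$ whenever they contain $s$. We call it the algebra \emph{defined by $h$}.

We use Kuratowski's theorem \cite{kuratowski} (see also \cite{ehmr}) in the following form: for $n\in\N$, a set of cardinality at most $\aleph_n$ carries an algebra with no free set of size $n+1$, while every algebra on $\omega_n$ has a free set of size $n$. In particular, no cardinal below $\aleph_\omega$ has the free subset property. The link between free sets and descending chains of subalgebras is also classical (cf.\ \cite{devlin}), and we include a proof.

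\begin{lemma}
\label{dcc}
An algebra with no infinite free set can be enlarged to an algebra, on the same set, with no infinite strictly decreasing sequence of subalgebras.
\end{lemma}

\begin{proof}
Well-order the underlying set. For each term $t(u,v)$ of the given algebra, where $u$ and $v$ are tuples of variables and $u$ has length $r\geq1$, add $r$ operations. At $(\gamma,v)$ they return the entries of a chosen tuple $u$ such that $t(u,v)=\gamma$ and all entries of $u$ are less than $\gamma$. If there is no such tuple, they return $\gamma$. Below, $\langle\cdot\rangle$ refers to the enlarged algebra.

Call a sequence $(\gamma_i)$ \emph{good} if $\gamma_i\notin\langle\gamma_j:j>i\rangle$ for all $i$. If $A_1\supsetneq A_2\supsetneq\cdots$ are subalgebras, then any choice of $\gamma_i\in A_i\setminus A_{i+1}$ is good. An infinite sequence is good exactly when all its finite initial segments are, so there is then a lexicographically least infinite good sequence $(\gamma_i)$.

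Its terms are distinct, so it has an increasing subsequence, which is not free in the original algebra. Hence for some $i$ we have $\gamma_i=t(u,v)$, where the entries of $u$ are less than $\gamma_i$ and those of $v$ are among the $\gamma_j$, $j>i$. By goodness $u$ is nonempty. Using the new operations, we may assume that its entries lie in $\langle\gamma_j:j\geq i\rangle$. By goodness again, one of them lies outside $\langle\gamma_j:j>i\rangle$. Substituting this entry for $\gamma_i$ gives a lexicographically smaller good sequence, a contradiction.
\end{proof}

\begin{lemma}
\label{breadth}
Let $n\in\N$ and $|\Gamma|\leq\aleph_n$. Any algebra on $\Gamma$ can be enlarged so that the intersection of each nonempty family of subalgebras is the intersection of at most $n$ of its members.
\end{lemma}

\begin{proof}
Add operations so that there is no free set of size $n+1$, and then apply Lemma \ref{dcc}. Every nonempty family of subalgebras now has a finite subfamily $A_1,\dots,A_k$ with the same intersection. Take $k$ minimal. If $k\geq2$, choose $\gamma_i\in\bigcap_{j\neq i}A_j\setminus A_i$ for each $i$. These $k$ points are distinct and form a free set, so $k\leq n$.
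\end{proof}

\section{Characterizing embeddability}
We split embeddability into $c_0(\kappa)$ into two properties. The first is a metric analogue of a condition of Freese and Nation \cite{fn} from lattice theory. The second is a form of the linear regularity used in convex feasibility problems \cite{bb}.

\begin{definition}
Let $\lambda\geq1$. A metric space $(X,d)$ has the \emph{$\lambda$-interpolation property} if for every $\varepsilon>0$ one can assign to each $x\in X$ a finite set $G(x)\subseteq X$ so that for all $x,y\in X$ there is $z\in G(x)\cap G(y)$ with
\[d(x,z)+d(z,y)\leq\lambda d(x,y)+\varepsilon.\]
We call $G$ an \emph{interpolation map with error $\varepsilon$}. The space has the \emph{interpolation property} if this holds for some $\lambda$.
\end{definition}

\begin{definition}
A family $\mathcal F$ of subsets of a metric space $(X,d)$ is \emph{$C$-regular} if $d(x,\bigcap\mathcal G)\leq C\sup_{Y\in\mathcal G}d(x,Y)$ for all $x\in X$ and all nonempty $\mathcal G\subseteq\mathcal F$. It is \emph{regular} if it is $C$-regular for some $C\in[1,\infty)$.
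\end{definition}

Note that the closures of the members of a $C$-regular family again form a $C$-regular family.

\begin{lemma}
\label{hereditary}
A metric space which bi-Lipschitz embeds into a space with the interpolation property has the interpolation property.
\end{lemma}

\begin{proof}
The property is clearly preserved by bi-Lipschitz bijections. So let $X$ be a nonempty subset of $Y$, and let $G$ be an interpolation map for $Y$ with constant $\lambda$ and error $\varepsilon$. For $z\in Y$, choose $\pi(z)\in X$ with $d(z,\pi(z))\leq d(z,X)+\varepsilon$. Then $d(x,\pi(z))\leq 2d(x,z)+\varepsilon$ for all $x\in X$. Thus $x\mapsto\pi(G(x))$ is an interpolation map for $X$ with constant $2\lambda$ and error $4\varepsilon$.
\end{proof}

Given a null system $(e_\gamma)_{\gamma\in\Gamma}$, a finite $S\subseteq\Gamma$ and $m\in\N$, let
\[P_m(S)=\Big\{\sum_{\gamma\in S}a_\gamma e_\gamma\ \Big|\ |a_\gamma|\leq m\mbox{ for all }\gamma\in S\Big\},\]
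with $P_m(\emptyset)=\{0\}$. The next lemma says that only finitely many of the $e_\gamma$ are of use in approximating a given vector by $m$ of them.

\begin{lemma}
\label{trace}
Let $(e_\gamma)_{\gamma\in\Gamma}$ be a null system for $X$. For all $x\in X$, $m\in\N$ and $\varepsilon>0$ there is a finite set $E=E(x,m,\varepsilon)\subseteq\Gamma$ such that
\[d(x,P_m(T\cap E))\leq d(x,P_m(T))+\varepsilon\]
for every $T\subseteq\Gamma$ with $|T|\leq m$.
\end{lemma}

\begin{proof}
For finite $S\subseteq\Gamma$, the Hahn--Banach theorem and the weak$^*$ density of $N\cap B_{X^*}$ give
\[d(x,P_m(S))=\sup_{x^*\in N\cap B_{X^*}}\Big(x^*(x)-m\sum_{\gamma\in S}|x^*(e_\gamma)|\Big).\]
Choose $x_S^*$ attaining the supremum up to $\varepsilon/2$. The set
\[\Phi(S)=\{\gamma\in\Gamma\ |\ |x_S^*(e_\gamma)|>\varepsilon/(2m^2)\}\]
is finite. Define finite sets by $E_0=\emptyset$ and $E_{j+1}=E_j\cup\bigcup_{S\subseteq E_j}\Phi(S)$, and let $E=E_m$.

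If $|T|\leq m$, there is $j\in\{0,\dots,m\}$ with $T\cap E_j=T\cap E_{j+1}$. Call this set $S$. Since $\Phi(S)\subseteq E_{j+1}$, the set $T\setminus S$ misses $\Phi(S)$. Therefore
\[d(x,P_m(T))\geq x_S^*(x)-m\sum_{\gamma\in T}|x_S^*(e_\gamma)|\geq d(x,P_m(S))-\varepsilon.\]
As $S\subseteq T\cap E$, the lemma follows.
\end{proof}

\begin{proposition}
\label{wcg}
A Banach space with a null system has the $3$-interpolation property.
\end{proposition}

\begin{proof}
Fix $\delta>0$. For each $m\in\N$ and each finite $S\subseteq\Gamma$, fix a finite $\delta$-dense subset $F_m(S)$ of the compact set $P_m(S)$. For $x\in X$, choose $m_x\in\N$ and $S_x\subseteq\Gamma$ with $|S_x|\leq m_x$ and $d(x,P_{m_x}(S_x))\leq\delta$. Define finite sets
\[T_x=S_x\cup\bigcup_{m\leq m_x}E(x,m,\delta),\qquad G(x)=\bigcup_{m\leq m_x}\ \bigcup_{S\subseteq T_x}F_m(S).\]

Take $x,y\in X$, say with $m=m_x\leq m_y$. The set $S=S_x\cap E(y,m,\delta)$ lies in $T_x\cap T_y$, so $F_m(S)\subseteq G(x)\cap G(y)$. By Lemma \ref{trace},
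\[d(y,P_m(S))\leq d(y,P_m(S_x))+\delta\leq\|x-y\|+2\delta.\]
Hence some $z\in F_m(S)$ satisfies $\|y-z\|\leq\|x-y\|+3\delta$, and then
\[\|x-z\|+\|z-y\|\leq\|x-y\|+2\|y-z\|\leq3\|x-y\|+6\delta.\qedhere\]
\end{proof}

For embedding into $\ell_\infty$, the interpolation property is enough.

\begin{proposition}
\label{linfty}
If $(X,d)$ has the $\lambda$-interpolation property and $\dens(X)\leq\mathfrak c$, then $X$ $\lambda$-Lipschitz embeds into $\ell_\infty$.
\end{proposition}

\begin{proof}
We have $|X|\leq\mathfrak c^{\aleph_0}=\mathfrak c$. By the Hewitt--Marczewski--Pondiczery theorem, there is a sequence $(\varphi_j)$ dense in $\mathbb R^X$ for the product topology. Let $G_k$ be an interpolation map with error $1/k$, and set
\[A_{j,k}=\{x\in X\ |\ |\varphi_j(x)-\varphi_j(z)|\leq d(x,z)+1/k\mbox{ for all }z\in G_k(x)\}.\]
Passing through an interpolating point gives $|\varphi_j(x)-\varphi_j(y)|\leq\lambda d(x,y)+3/k$ for $x,y\in A_{j,k}$. So if $A_{j,k}\neq\emptyset$, the function
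\[f_{j,k}(x)=\inf_{a\in A_{j,k}}\big(\varphi_j(a)+\lambda d(x,a)\big)\]
is finite on $X$, has Lipschitz constant at most $\lambda$, and satisfies $\varphi_j-3/k\leq f_{j,k}\leq\varphi_j$ on $A_{j,k}$. Fix $O\in X$. The countably many functions $f_{j,k}-f_{j,k}(O)$ are the coordinates of a map $f\colon X\to\ell_\infty$ with $\mathrm{Lip}(f)\leq\lambda$.

Given $x,y\in X$ and $k\in\N$, choose $j$ so that $|\varphi_j-d(\cdot,y)|\leq1/(2k)$ on the finite set $\{x,y\}\cup G_k(x)\cup G_k(y)$. Then $x,y\in A_{j,k}$, and
\[f_{j,k}(x)-f_{j,k}(y)\geq\varphi_j(x)-\varphi_j(y)-3/k\geq d(x,y)-4/k.\]
Thus $\|f(x)-f(y)\|_\infty\geq d(x,y)$.
\end{proof}

A regular cover by separable sets leads naturally to covers in which each point lies in countably many members. The interpolation property lets us replace ``countably'' by ``finitely''.

\begin{proposition}
\label{covers}
If $(X,d)$ has the $\lambda$-interpolation property and a $C$-regular cover $\mathcal F$ by separable sets, then $\Delta_X^{(c)}(R)\leq((\lambda+1)C+2)R$ for all $R\in[0,\infty)$.
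\end{proposition}

\begin{proof}
For $R=0$, use the cover by singletons. Fix $R,\varepsilon>0$ and put $r=(\lambda+1)R/2+\varepsilon$. Let $G$ be an interpolation map with error $\varepsilon$. By paracompactness, $X$ has a point-finite open cover $\mathcal W$ with $\diam(\mathcal W)\leq\varepsilon$.

For each $z\in X$, choose $Y_z\in\mathcal F$ containing $z$. A member of $\mathcal W$ which meets $Y_z$ meets a fixed countable dense subset of $Y_z$. So there are only countably many such members, and we list them, possibly with repetitions, as $W(z,1),W(z,2),\dots$.

Let $x\in X$. We have $d(x,Y_z)<r$ for all $z\in B_r(x)$, so by regularity there is $w_x\in\bigcap_{z\in B_r(x)}Y_z$ with $d(x,w_x)\leq Cr+\varepsilon$. Choose $W_x\in\mathcal W$ containing $w_x$. It occurs in the list of every $z\in B_r(x)$. As $G(x)$ is finite, there is $p(x)\in\N$ such that
\[W_x\in\{W(z,i)\ |\ i\leq p(x)\}\quad\mbox{for every }z\in G(x)\cap B_r(x).\]
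For $y\in X$ and $W\in\mathcal W$, define
\begin{align*}
H(y)&=\{W(z,i)\ |\ z\in G(y),\ i\leq p(y)\},\\
U_W&=\{y\in X\ |\ W\in H(y)\mbox{ and }d(y,W)\leq Cr+R+\varepsilon\}.
\end{align*}
Each $H(y)$ is finite, so $\mathcal U=\{U_W\}_{W\in\mathcal W}$ is point-finite. Also $\diam(\mathcal U)\leq2Cr+2R+3\varepsilon$.

Let $A\subseteq X$ be nonempty with $\diam(A)<R$, and choose $x\in A$ with $p(x)$ minimal. We claim that $A\subseteq U_{W_x}$. Given $y\in A$, take an interpolating point $z\in G(x)\cap G(y)$. Then
\[2d(x,z)\leq d(x,z)+d(z,y)+d(y,x)\leq(\lambda+1)R+\varepsilon<2r.\]
Hence $W_x=W(z,i)$ for some $i\leq p(x)\leq p(y)$, so $W_x\in H(y)$. Moreover $d(y,W_x)\leq d(y,x)+d(x,w_x)\leq R+Cr+\varepsilon$. This proves the claim. Thus $\mathcal U$ is a cover with $\mathcal L(\mathcal U)\geq R$, and it remains to let $\varepsilon\to0$.
\end{proof}

Conversely, point-finite covers produce regular families.

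\begin{lemma}
\label{saturation}
Let $(X,d)$ be a metric space with $\Delta_X^{(c)}(R)\leq KR$ for all $R$, where $K\geq1$, and let $C>2K$. There is a $C$-regular family $\mathcal Q$ of subsets of $X$ such that every $S\subseteq X$ lies in a smallest member $Q(S)$, which is countable if $S$ is and satisfies
\[Q(S)=\bigcup\{Q(s)\ |\ s\subseteq S\mbox{ finite}\}.\]
If $X$ is a normed space, the members of $\mathcal Q$ can be taken to be $\mathbb Q$-linear subspaces.
\end{lemma}

\begin{proof}
For each rational $r>0$, take a point-finite cover $\mathcal U_r$ by nonempty sets with $\mathcal L(\mathcal U_r)>2r$ and $\diam(\mathcal U_r)\leq Cr$. Choose $z_U\in U$ for every $U\in\bigcup_r\mathcal U_r$. Let $\mathcal Q$ consist of the sets (in the normed case, the $\mathbb Q$-linear subspaces) which contain $z_U$ whenever they meet $U$. This family contains $X$ and is closed under intersections and directed unions, which gives the existence of $Q(S)$ and the formula. A countable set meets only countably many $U$, so closing it off in $\omega$ steps yields a countable member of $\mathcal Q$.

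Let $\mathcal G\subseteq\mathcal Q$ be nonempty, and let $r>\sup_{Q\in\mathcal G}d(x,Q)$ be rational. Some $U\in\mathcal U_r$ contains $B_r(x)$, and therefore meets every $Q\in\mathcal G$. Then $z_U\in\bigcap\mathcal G$ and $d(x,z_U)\leq Cr$.
\end{proof}

Below $\aleph_\omega$, regular covers come for free.

\begin{proposition}
\label{small}
Let $n\in\N$.
\begin{enumerate}[(i)]
\item A metric space $X$ with the $\lambda$-interpolation property and $\dens(X)\leq\aleph_n$ has a $(\lambda+1)^{n-1}$-regular cover by separable sets.
\item A Banach space $X$ with a null system $(e_\gamma)_{\gamma\in\Gamma}$, $|\Gamma|\leq\aleph_n$, has a $(2n-1)$-regular cover by separable closed subspaces.
\end{enumerate}
\end{proposition}

\begin{proof}
(i): Let $D\subseteq X$ be dense with $|D|\leq\aleph_n$. By moving each point of $X$ to a nearby point of $D$, we obtain interpolation maps $G_k$ with error $1/k$ whose values are subsets of $D$. Apply Lemma \ref{breadth} to the algebra on $D$ defined by $h(s)=\bigcup_{a\in s}\bigcup_kG_k(a)$. If $A,B$ are subalgebras, $a\in A$, $b\in B$ and $x\in X$, then an interpolating point $z\in G_k(a)\cap G_k(b)$ lies in $A\cap B$ and satisfies
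\[2d(x,z)\leq d(x,a)+d(x,b)+\lambda d(a,b)+1/k.\]
Hence $d(x,A\cap B)\leq(\lambda+1)\max\{d(x,A),d(x,B)\}$. Since every intersection of subalgebras reduces to one with at most $n$ terms, the closures of the countable subalgebras form the required cover.

(ii): Let $h(s)$ be the union of the sets $E(x,m,1/k)$ of Lemma \ref{trace}, over all $m,k\in\N$ and all rational linear combinations $x$ of $(e_\gamma)_{\gamma\in s}$. Apply Lemma \ref{breadth} to the algebra on $\Gamma$ defined by $h$.

Let $A,B$ be subalgebras and let $a$ be a nonzero rational linear combination of $(e_\gamma)_{\gamma\in A}$. Then $E(a,m,1/k)\subseteq A$ for all $m,k$. So Lemma \ref{trace} gives $d(a,X_{A\cap B})\leq d(a,P_m(T))$ whenever $T\subseteq B$ and $|T|\leq m$. The union of these sets $P_m(T)$ is dense in $X_B$. Thus $d(a,X_{A\cap B})\leq d(a,X_B)$, and by continuity this holds for all $a\in X_A$. For $x\in X$ and $a\in X_A$ it follows that $d(x,X_{A\cap B})\leq2\|x-a\|+d(x,X_B)$, and so
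\[d(x,X_{A\cap B})\leq2d(x,X_A)+d(x,X_B).\]
Therefore $d(x,X_{A_1\cap\dots\cap A_k})\leq(2k-1)\max_id(x,X_{A_i})$ for any subalgebras $A_1,\dots,A_k$. As in (i), the spaces $X_A$ with $A$ a countable subalgebra form the required cover.
\end{proof}

\begin{theorem}
\label{metric}
A metric space bi-Lipschitz embeds into some $c_0(\kappa)$ if and only if it has the interpolation property and a regular cover by separable sets. For spaces of density less than $\aleph_\omega$, the interpolation property alone is necessary and sufficient.
\end{theorem}

\begin{proof}
Sufficiency follows from Propositions \ref{covers} and \ref{small}(i) and Theorem \ref{swift}(i). A space which embeds into $c_0(\kappa)$ has the interpolation property by Proposition \ref{wcg} and Lemma \ref{hereditary}. It has a regular cover by countable sets by Theorem \ref{swift}(ii) and Lemma \ref{saturation}.
\end{proof}

We can now prove the main result. The proof uses only that the ambient space has a null system.

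\begin{theorem}
\label{main}
Let $X$ be a closed subspace of a Banach space which is WCG or has a $1$-unconditional basis.
\begin{enumerate}[(i)]
\item If $\dens(X)\leq\mathfrak c$, then $X$ $3$-Lipschitz embeds into $\ell_\infty$.
\item If $n\geq 1$ and $\dens(X)\leq\aleph_n$, then $X$ $16n$-Lipschitz embeds into $c_0^+(\omega_n)$.
\item Whatever its density, $X$ coarsely (equivalently, uniformly or bi-Lipschitz) embeds into some $c_0(\kappa)$ if and only if $X$ is the union of a regular family of separable closed linear subspaces.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Z$ be the ambient space and $(e_\gamma)_{\gamma\in\Gamma}$ a null system for it. There is $A\subseteq\Gamma$ with $X\subseteq Z_A$ and $|A|\leq\max\{\aleph_0,\dens(X)\}$. By Proposition \ref{wcg}, $Z_A$ has the $3$-interpolation property.

(i): Apply Proposition \ref{linfty} to $Z_A$.

(ii): Propositions \ref{small}(ii) and \ref{covers} give $\Delta_{Z_A}^{(c)}(R)\leq(8n-2)R$. Apply Theorem \ref{swift}(i).

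(iii): By Lemma \ref{hereditary}, $X$ has the interpolation property, so the condition is sufficient by Theorem \ref{metric}. Conversely, if $X$ embeds, then by Theorem \ref{swift} we may apply Lemma \ref{saturation}. The closures of the countable members of $\mathcal Q$ form the required family.
\end{proof}

\begin{corollary}
\label{cotype}
A subspace of a WCG space which has nontrivial cotype, and in particular a superreflexive space, coarsely, uniformly or bi-Lipschitz embeds into some $c_0(\kappa)$ if and only if its density is less than $\aleph_\omega$.
\end{corollary}

\begin{proof}
By \cite{hjs}, no space of nontrivial cotype and density at least $\aleph_\omega$ admits such an embedding. The converse is Theorem \ref{main}(ii).
\end{proof}

\section{Reflexive spaces with the coarse Stone property}
We now drop the cotype assumption and consider large densities. Following \cite{dlt}, let $\mathrm{Pl}_1(\kappa)$ be the statement that for every coloring of the finite sequences from $\kappa$ with countably many colors, there are disjoint infinite sets $H_1,H_2,\ldots\subseteq\kappa$ such that each product $H_1\times\dots\times H_m$ is monochromatic. The idea of testing a cover on sums of separated vectors, used in the next proof, comes from \cite{pr} and \cite{hs}.

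\begin{proposition}
\label{obstruction}
Let $\kappa$ be uncountable, and let $X$ be a Banach space with $\dens(X)\geq\kappa$ which coarsely embeds into some $c_0(\Gamma)$.
\begin{enumerate}[(i)]
\item If $\kappa$ has the free subset property, then some quotient of $X$ contains an isomorphic copy of $c_0$. In particular, $X$ is not reflexive.
\item If $\mathrm{Pl}_1(\kappa)$ holds, then $X$ contains an isomorphic copy of $c_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Riesz's lemma and transfinite induction, there are unit vectors $(x_\alpha)_{\alpha<\kappa}$ with mutual distances greater than $1/2$. By Theorem \ref{swift}, $\Delta_X^{(c)}$ is bounded by a linear function. We use the Bessaga--Pe\l czy\'nski theorem (see \cite{lt}): a Banach space contains $c_0$ if it has a sequence $(u_i)$ with $\inf_i\|u_i\|>0$ whose signed sums $\sum_{i\leq m}\pm u_i$ are uniformly bounded.

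(i): Take $C$ and a family $\mathcal Q$ of $\mathbb Q$-linear subspaces from Lemma \ref{saturation}. For finite $s\subseteq\kappa$, the set
\[h(s)=\{\alpha<\kappa\ |\ d(x_\alpha,Q(\{x_\beta\}_{\beta\in s}))<1/4\}\]
is countable. Let $\{\alpha_i\}_{i\in\N}$ be an infinite free set for the algebra defined by $h$. Put $Q_i=Q(\{x_{\alpha_j}\}_{j\neq i})$, and let $Y$ be the closure of $\bigcap_iQ_i$, a linear subspace of $X$. By freeness, $d(x_{\alpha_i},Y)\geq d(x_{\alpha_i},Q_i)\geq1/4$. On the other hand, any $v=\sum_{j\leq m}\pm x_{\alpha_j}$ satisfies $d(v,Q_i)\leq1$ for all $i$, so $d(v,Y)\leq C$ by regularity. Hence $X/Y$ contains $c_0$.

(ii): Let $\mathcal U$ be a point-finite cover with $\mathcal L(\mathcal U)>2$ and $\diam(\mathcal U)<\infty$. For each $x\in X$, fix a list of the members of $\mathcal U$ containing $x$. For $s=(\alpha_1,\dots,\alpha_m)$, let $v_s=\sum_ix_{\alpha_i}$, and let $s^i$ be $s$ with its $i$-th term deleted. Choose $U_s\in\mathcal U$ containing the closed ball of radius $1$ about $v_s$. Color $s$ by $(k_1,\dots,k_m)$, where $k_i$ is the position of $U_s$ in the list of $v_{s^i}$.

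Let $(H_i)$ be given by $\mathrm{Pl}_1(\kappa)$. If $s,t\in H_1\times\dots\times H_m$ differ only in the $i$-th term, then $s^i=t^i$, and so $U_s=U_t$. Thus $U_s$ is constant on this product. Choosing distinct $\alpha_i,\beta_i\in H_i$, we get $\|\sum_{i\leq m}\pm(x_{\alpha_i}-x_{\beta_i})\|\leq\diam(\mathcal U)$ for all $m$ and all signs.
\end{proof}

For the converse of (i), we build regularity into the definition of a norm, in the spirit of Tsirelson's construction \cite{tsirelson}. Suppose $\kappa$ is infinite and fails the free subset property. By Lemma \ref{dcc}, fix an algebra on $\kappa$ with no infinite strictly decreasing sequence of subalgebras. Call a seminorm $p$ on the space $c_{00}(\kappa)$ of finitely supported vectors \emph{admissible} if it satisfies the following conditions:
\begin{enumerate}[(a)]
\item $p(x)\leq p(y)$ whenever $|x|\leq|y|$, and $p(e_\gamma)\leq1$ for each unit vector $e_\gamma$.
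\item If $\mathcal A$ is a nonempty family of subalgebras and $\supp(x)\cap\bigcap\mathcal A=\emptyset$, then
\[p(x)\leq2\max_{A\in\mathcal A}p(x\one_{\kappa\setminus A}).\]
\end{enumerate}
The supremum norm is admissible, and every admissible seminorm is dominated by the $\ell_1$ norm. So the pointwise supremum $\|\cdot\|$ of all admissible seminorms is a norm with $\|\cdot\|\geq\|\cdot\|_\infty$, and it is itself admissible.

Call $D\subseteq\kappa$ \emph{bad} if there are disjointly supported vectors $u_1,u_2,\ldots\in c_{00}(D)$ with $\inf_j\|u_j\|>0$ and $\sup_m\|\sum_{j\leq m}u_j\|<\infty$.

\begin{lemma}
\label{nobad}
The set $\kappa$ is not bad.
\end{lemma}

\begin{proof}
Otherwise, by the chain condition, there is a minimal bad subalgebra $D$. Let $(u_j)$ witness that it is bad, and put $\varepsilon=1/10$.

We first apply James's blocking argument \cite{james}. The numbers $b_k=\sup_m\|\sum_{j=k}^mu_j\|$ decrease to some $b>0$. Choose $k$ with $b_k<b\sqrt{1+\varepsilon}$. Then choose successive intervals $I_1<I_2<\cdots$ beyond $k$ so that each $v_i=\sum_{j\in I_i}u_j$ has norm greater than $b/\sqrt{1+\varepsilon}$. The vectors $x_i=|v_i|/\|v_i\|$ are nonnegative, normalized and disjointly supported in $D$, and
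\begin{equation}
\label{flat}
\|x_1+\dots+x_m\|\leq1+\varepsilon\quad\mbox{for all }m.
\end{equation}
Let $f_j$ be a positive functional of norm one, supported on $\supp(x_j)$, with $f_j(x_j)=1$.

Put $F=\supp(x_1)$, and let $\mathcal K$ be the set of subalgebras which do not contain $F$. Since the operations are finitary and $F$ is finite, $\mathcal K$ is closed in $\{0,1\}^\kappa$, hence compact. The set
\[B=\{y\in[-1,1]^\kappa\ |\ \|y\one_S\|\leq1\mbox{ for all finite }S\subseteq\kappa\}\]
is also compact. The functions $\psi_j(A,y)=f_j(|y|\one_A)$ are continuous on $\mathcal K\times B$, with values in $[0,1]$.

We claim that $\psi_j\to0$ pointwise. If $\psi_j(A,y)\geq\delta>0$ for infinitely many $j$, then the corresponding vectors $y\one_{A\cap\supp(x_j)}$ show that $A\cap D$ is bad. But $A\cap D$ is a proper subalgebra of $D$, because $F\subseteq D$ and $F\not\subseteq A$. This contradicts minimality and proves the claim.

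By dominated convergence, $(\psi_j)$ is weakly null in $C(\mathcal K\times B)$. By Mazur's theorem, there is a convex combination $g$ of $f_2,\dots,f_m$, for some $m$, such that
\begin{equation}
\label{mazur}
g(|y|\one_A)\leq\varepsilon\|y\|\quad\mbox{for all }A\in\mathcal K\mbox{ and }y\in c_{00}(\kappa).
\end{equation}
Let $\theta=2/(3+2\varepsilon)$, and define a seminorm by
\[q(y)=\max\big\{\|y\|,\ \theta\big(\|y\one_F\|+g(|y|)\big)\big\}.\]
It satisfies (a), since $g$ is positive, has norm at most one, and is supported off $F$.

To check (b), suppose $\supp(y)\cap\bigcap\mathcal A=\emptyset$ and put $M=\max_{A\in\mathcal A}\|y\one_{\kappa\setminus A}\|$. Then $\|y\|\leq2M$, and it suffices to show that $q(y)\leq2M$. If $\supp(y)$ misses $F$, then $q(y)=\|y\|$. Otherwise some $A\in\mathcal A$ omits a point of $F$, so $A\in\mathcal K$. By \eqref{mazur},
\[g(|y|)\leq\|y\one_{\kappa\setminus A}\|+\varepsilon\|y\|\leq(1+2\varepsilon)M.\]
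Therefore $\theta(\|y\one_F\|+g(|y|))\leq\theta(3+2\varepsilon)M=2M$.

Thus $q$ is admissible, and so $q\leq\|\cdot\|$. But $q(x_1+\dots+x_m)\geq2\theta=5/4$, contradicting \eqref{flat}.
\end{proof}

\begin{theorem}
\label{large}
For an infinite cardinal $\kappa$, the following are equivalent:
\begin{enumerate}[(i)]
\item $\kappa$ does not have the free subset property.
\item Some reflexive space of density $\kappa$ with a $1$-unconditional basis $16$-Lipschitz embeds into $c_0^+(\kappa)$.
\item Some reflexive space of density at least $\kappa$ coarsely embeds into some $c_0(\Gamma)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) $\Rightarrow$ (ii): Let $X$ be the completion of $c_{00}(\kappa)$ under the $2$-convexification $\|x\|_X=\|x^2\|^{1/2}$ of the norm above, where the square is taken coordinatewise (see \cite{lt}). The unit vectors form a normalized $1$-unconditional basis of $X$, and $\dens(X)=\kappa$.

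Let $A\subseteq\kappa$ be countably infinite. The basis of $X_A$ is boundedly complete. Otherwise there would be a block sequence with norms bounded below and bounded partial sums, and the squares of its terms would contradict Lemma \ref{nobad}. The basis is also shrinking, since disjointly supported vectors satisfy $\|\sum u_j\|_X^2\leq\sum\|u_j\|_X^2$, so that bounded block sequences are weakly null. By James's theorem (see \cite{lt}), $X_A$ is reflexive. Every separable subspace of $X$ lies in such an $X_A$, so $X$ is reflexive.

For any $A\subseteq\kappa$ we have $d(x,X_A)=\|x\one_{\kappa\setminus A}\|_X$. Let $\mathcal A$ be a nonempty family of subalgebras with intersection $I$. For $x\in c_{00}(\kappa)$, condition (b) applied to $x^2\one_{\kappa\setminus I}$ gives
\[d(x,X_I)\leq\sqrt2\sup_{A\in\mathcal A}d(x,X_A).\]
Both sides are Lipschitz in $x$, so this holds on all of $X$. Hence the spaces $X_A$ with $A$ a countable subalgebra form a $\sqrt2$-regular cover of $X$. By Propositions \ref{wcg} and \ref{covers}, $\Delta_X^{(c)}(R)\leq(4\sqrt2+2)R$. As $4\sqrt2+2<8$, Theorem \ref{swift}(i) gives (ii).

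(ii) $\Rightarrow$ (iii): A bi-Lipschitz embedding is a coarse embedding.

(iii) $\Rightarrow$ (i): A cardinal with the free subset property is uncountable, so Proposition \ref{obstruction}(i) applies.
\end{proof}

\begin{corollary}
\label{independence}
Over ZFC, each of the following statements is equiconsistent with the existence of a measurable cardinal:
\begin{enumerate}[(i)]
\item Every Banach space of density at least $\aleph_\omega$ which coarsely embeds into some $c_0(\Gamma)$ contains an isomorphic copy of $c_0$.
\item A reflexive space coarsely embeds into some $c_0(\Gamma)$ if and only if its density is less than $\aleph_\omega$.
\end{enumerate}
On the other hand, it is consistent relative to ZFC that for every infinite $\kappa$ some reflexive space of density $\kappa$ bi-Lipschitz embeds into $c_0(\kappa)$.
\end{corollary}

\begin{proof}
Di Prisco and Todorcevic \cite{dt} (see also \cite[Section 3]{dlt}) showed that if there is a measurable cardinal, then $\mathrm{Pl}_1(\aleph_\omega)$ holds in a forcing extension. This principle implies (i) by Proposition \ref{obstruction}(ii), and (i) implies (ii) by Theorem \ref{main}. By Theorem \ref{large}, (ii) implies that $\aleph_\omega$ has the free subset property. Koepke \cite{koepke} showed that there is then an inner model with a measurable cardinal.

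Devlin and Paris \cite{dp} showed that if $V=L$, then a cardinal with the free subset property is at least the first $\omega$-Erd\H{o}s cardinal, which is inaccessible. So the last assertion holds, by Theorem \ref{large}, in any model of $V=L$ without inaccessible cardinals.
\end{proof}

We do not know whether the free subset property can replace $\mathrm{Pl}_1(\kappa)$ in Proposition \ref{obstruction}(ii).

\section{Spaces with large distortion}
We finish with three examples which delimit Theorem \ref{main}.

\begin{proposition}
Let $X$ be the WCG subspace of $\ell_\infty(\omega_1)$ spanned by $c_0(\omega_1)$ and the constant function $\one$. If $X$ $K$-Lipschitz embeds into $\ell_\infty$, then $K\geq3$.
\end{proposition}

\begin{proof}
Let $x_\gamma=2e_\gamma-\one$ and $y_\gamma=-2e_\gamma$. Then $\|x_\gamma-y_\gamma\|=3$, while $\|x_\gamma-y_\beta\|=1$ for $\beta\neq\gamma$. Scale the embedding so that it is noncontracting with Lipschitz constant at most $K$, and fix $\varepsilon>0$. For each $\gamma$, some coordinate $f$ of the embedding, taken with a suitable sign, satisfies $f(x_\gamma)-f(y_\gamma)>3-\varepsilon$. There are only countably many choices of $f$, so one of them serves two distinct indices $\beta$ and $\gamma$. Then
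\[6-2\varepsilon<\big(f(x_\gamma)-f(y_\beta)\big)+\big(f(x_\beta)-f(y_\gamma)\big)\leq2K.\qedhere\]
\end{proof}

Taking $p$ close to $1$ in the next proposition shows that the bound $16n$ has the right order, even for superreflexive spaces. It is a quantitative form of the argument of Pelant and R\"odl \cite{pr}.

\begin{proposition}
Let $n\geq2$ and $1\leq p<\infty$. If $\ell_p(\omega_n)$ $K$-Lipschitz embeds into some $c_0(\Gamma)$, then $K\geq n^{1/p}/4$.
\end{proposition}

\begin{proof}
Let $C>4K$, and take a $C$-regular family $\mathcal Q$ of $\mathbb Q$-linear subspaces from Theorem \ref{swift}(ii) and Lemma \ref{saturation}. Let $h(s)$ be the union of the supports of the vectors in $Q(\{e_\gamma\}_{\gamma\in s})$. By Kuratowski's theorem, the algebra defined by $h$ has a free set $\{\gamma_1,\dots,\gamma_n\}$. All vectors in $Q_i=Q(\{e_{\gamma_j}\}_{j\neq i})$ vanish at $\gamma_i$. For $v=\sum_ie_{\gamma_i}$ we obtain
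\[n^{1/p}\leq d\Big(v,\bigcap_iQ_i\Big)\leq C\max_id(v,Q_i)\leq C.\qedhere\]
\end{proof}

A Banach space is \emph{weakly Lindel\"of determined} if it has a subset with dense span on which every functional is countably supported. Every WCG space has this property.

\begin{proposition}
There is a weakly Lindel\"of determined space of density at most $\mathfrak c$ which does not bi-Lipschitz embed into $\ell_\infty$, and does not coarsely embed into any $c_0(\Gamma)$.
\end{proposition}

\begin{proof}
Let $S\subseteq\omega_1$ be stationary with stationary complement. Let $T$ be the tree of closed bounded subsets of $\omega_1$ contained in $S$, ordered by end-extension. Then $|T|\leq\mathfrak c$, and $T$ has no uncountable chain, since the union of one would be a closed unbounded subset of $S$. By Baumgartner, Harrington and Kleinberg \cite{bhk}, forcing with $T$ preserves $\omega_1$ and adds a strictly increasing chain $(t_\alpha)_{\alpha<\omega_1}$ in $T$.

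Let $e_t\in\ell_\infty(T)$ be the indicator of $\{s\in T\ |\ s\geq t\}$, and let $X$ be the closed span of these vectors. Incomparable nodes give disjointly supported vectors. So for $x^*\in X^*$ and $\varepsilon>0$, antichains in $\{t\ |\ |x^*(e_t)|>\varepsilon\}$ have size at most $\|x^*\|/\varepsilon$. By Dilworth's theorem this set is a finite union of chains, hence countable. Thus $X$ is weakly Lindel\"of determined.

Suppose $X$ bi-Lipschitz embeds into $\ell_\infty$. The restriction of the embedding to the rational span of $(e_t)$ is still a bi-Lipschitz embedding into $\ell_\infty$ in the forcing extension. There, for finitely supported rational $(a_\alpha)$,
\[\Big\|\sum_\alpha a_\alpha e_{t_\alpha}\Big\|=\max_{\beta<\omega_1}\Big|\sum_{\alpha\leq\beta}a_\alpha\Big|=\Big\|\sum_\alpha a_\alpha\one_{(\alpha,\omega_1]}\Big\|_\infty.\]
The functions on the right are dense in $C[1,\omega_1]$, which is isometric to $C[0,\omega_1]$. So in the extension $C[0,\omega_1]$ bi-Lipschitz embeds into $\ell_\infty$. This contradicts Kalton's theorem \cite{kalton}, which holds in every model of ZFC.

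Finally, if $X$ coarsely embedded into some $c_0(\Gamma)$, it would bi-Lipschitz embed into $c_0(\mathfrak c)$ by Theorem \ref{swift}(iii), and hence into $\ell_\infty$ by Theorem \ref{main}(i).
\end{proof}

\end{document}
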